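\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{chngcntr}
\usepackage[colorlinks=true]{hyperref}

\counterwithout{subsection}{section}
\counterwithin{equation}{subsection}
\renewcommand{\thesection}{\Alph{section}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\shJ}{\mathscr{J}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Sym}{Sym}

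\begin{document}

\title{Fujita invariants and lines on complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use the minimal model program and a vanishing theorem to give the optimal
bound for the Fujita invariant of a subvariety of a smooth complex complete
intersection, in terms of its codimension. We deduce the de Jong--Debarre
conjecture on lines, for Fano hypersurfaces and for Fano complete
intersections. We also obtain sharp dimension bounds for the spaces of rational
curves of any degree, and for the spaces of linear subspaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\PP^N$ be a smooth complex complete intersection of dimension
$n\ge 2$, defined by equations of degrees $d_1,\ldots,d_c\ge 2$. Its
\emph{index} is the integer
$$r=N+1-(d_1+\cdots+d_c).$$
Thus $\omega_X\simeq\shO_X(-r)$, and $X$ is Fano when $r\ge 1$. The lines on $X$
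are parametrized by a closed subscheme $F_1(X)$ of the Grassmannian. A count of
equations shows that each of its components has dimension at least $n+r-3$, and
equality holds when $X$ is general \cite{DM}. A conjecture of de Jong and
Debarre predicts that equality holds for \emph{every} smooth Fano hypersurface.

For hypersurfaces of degree $d$, the case $d\le 3$ is classical. The case $d=4$
is due to Collino \cite{Collino}, the case $d=5$ to Debarre, and the cases
$d\le 8$ to Beheshti \cite{Beh1}, \cite{Beh2}; see also \cite{LaT}. Harris,
Mazur and Pandharipande \cite{HMP} proved the conjecture when $N$ is very large
with respect to $d$, and Beheshti and Riedl \cite{BR} proved it for
$N\ge 2d-4$. Canning \cite{Canning} extended the conjecture to Fano complete
intersections, and verified it when $\sum d_i\le 7$. Our first result
establishes it in general.

\begin{introthm}\label{thm:lines}
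Let $X$ be a smooth complete intersection of dimension $n$ and index $r$.
\begin{enumerate}
\item If $r\ge 1$, then $F_1(X)$ is a local complete intersection of pure
dimension $n+r-3$.
\item If $r\ge 2$, then $F_1(X)$ is reduced. If $r\ge 3$, then it is normal and
irreducible.
\item If $r\le 1$, then $\dim F_1(X)\le n-2$. Each component of dimension $n-2$
is the closure of the set of lines lying in the members of an
$(n-2k)$-dimensional family of $k$-planes on $X$, for some $k\ge 1$.
\end{enumerate}
\end{introthm}

The conditions on $r$ for the expected dimension, for reducedness and for
normality are all optimal; see Example~\ref{ex:lines}.

A family of lines that covers $X$ has at most the expected dimension, so the
problem concerns the proper subvarieties swept out by lines. These can be very
singular. We control them through the following birational invariant.

\begin{definition*}
Let $Z\subseteq\PP^N$ be an irreducible variety of positive dimension, let
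$Y\to Z$ be a resolution of singularities, and let $H$ be the pullback to $Y$ of
the hyperplane class. The \emph{Fujita invariant} of $Z$ is
$$a(Z)=\min\{t\ge 0\mid K_Y+tH\ \text{is pseudoeffective}\}.$$
\end{definition*}

Subvarieties with large Fujita invariant are the expected accumulating
subvarieties in Manin's conjecture, and they have been studied from this point
of view in \cite{LTT} and \cite{HJ}. Lehmann and Tanimoto \cite{LT} showed that
on a Fano variety they account for the families of rational curves of excess
dimension; for recent results in the converse direction, see \cite{JLR}. The
main result of the paper says how large the invariant can be on a complete
intersection. There is no hypothesis on the degrees, and $X$ need not be Fano.

\begin{introthm}\label{thm:main}
Let $X$ be a smooth complete intersection of index $r$, and let $Z\subseteq X$
be an irreducible subvariety of positive dimension and of codimension $k$. Then
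$$a(Z)\le\max\{r-k,\ k+1\}.$$
If $a(Z)=k+1>r-k$, then $Z$ is covered by linear spaces of dimension $k$.
\end{introthm}

The value $r-k$, when positive, is attained by general linear sections. For
$1\le k\le n/2$, the value $k+1$ is attained by cones on the Fermat
hypersurface. For $k>n/2$ the elementary bound $a(Z)\le\dim Z+1$ is at least as
good, and it is attained on the Fermat hypersurface as well; see
Example~\ref{ex:Fermat}.

Theorem~\ref{thm:main} applies equally well to rational curves of higher degree.
We denote by $\Mor_e(\PP^1,X)$ the scheme of morphisms of degree $e$; its
expected dimension is $re+n$.

\begin{introthm}\label{thm:curves}
Let $X$ be a smooth complete intersection of dimension $n$ and index $r$, and
let $h=\lfloor n/2\rfloor$. For every $e\ge 1$ we have
$$\dim\Mor_e(\PP^1,X)\le\max\{re+n,\ e(h+1)+n-h\},$$
with equality when $X$ is a Fermat hypersurface.
\end{introthm}

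Hence all smooth hypersurfaces of dimension $n$ and index $r$ have a space of
degree $e$ rational curves of the expected dimension if and only if
$e(r-1)\ge(e-1)h$. For comparison, the expected dimension was obtained for
cubics by Coskun and Starr \cite{CS}, for $N$ exponentially large in $d$ by the
circle method \cite{BV}, \cite{BS}, and for $d\le (N+e)/(e+1)$ in \cite{BR}. The
case of general hypersurfaces is treated in \cite{RY}.

There is a similar statement for the scheme $F_m(X)$ of $m$-planes on $X$.

\begin{introthm}\label{thm:planes}
With the same notation, for $1\le m\le h$ we have
$$\dim F_m(X)\le\max\{n+m(r-m-2),\ (m+1)(h-m)+n-2h\}.$$
If $m(r-1)\le(m-1)h$, for instance if $r\le 1$, then the maximum is the second
term, and equality holds when $X$ is a Fermat hypersurface.
\end{introthm}

For $n=2m$ this contains Starr's theorem \cite[Appendix]{BHB} that a smooth
hypersurface of degree at least $3$ contains only finitely many linear spaces of
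half its dimension. When $m\ge 2$ and the first term is the larger one, we do
not claim that the bound is optimal.

Finally, singularities of $X$ affect the bounds only through the dimension of
the singular locus.

\begin{introthm}\label{thm:singular}
Let $X$ be a complete intersection of dimension $n$ and index $r$, whose
singular locus has dimension at most $s$, where $s\ge -1$. Every irreducible
subvariety $Z\subseteq X$ of positive dimension and of codimension $k$ satisfies
$$a(Z)\le\max\{r-k,\ k+s+2\}.$$
Moreover, $\dim F_1(X)\le\max\{n+r-3,\ n+s-1\}$. In particular, $F_1(X)$ has the
expected dimension if $s\le r-2$.
\end{introthm}

Let us describe the proof of Theorem~\ref{thm:main}. Restricting differential
forms from $X$ to $Z$ gives a nonzero section of $\Omega^k_X(r)\otimes\omega_Y$
on a resolution $Y$ of $Z$. Such sections are a standard tool in the study of
subvarieties of very general complete intersections \cite{Ein}, \cite{Voisin},
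where the positivity comes from varying $X$. Here $X$ is fixed. We use instead
that $\Omega_X^k(k)$ embeds in a bundle with a resolution of length $k$ by sums
of nonpositive line bundles, so that the section is ruled out by the vanishing
of certain cohomology groups in degrees $\le k$. On $Y$ there is no reason for
these to vanish. We therefore pass, as in \cite{LTT} and \cite{HJ}, to a minimal
model for $K_Y+a(Z)H$, and then to a general fiber of its Iitaka fibration,
where Kawamata--Viehweg vanishing applies. The map to $X$ is now only rational.
The key point is that its indeterminacy locus has codimension greater than
$a(Z)$. When $a(Z)\ge k+1$, removing this locus does not change the cohomology
in the degrees that we need.

\section{Preliminaries}

We work over $\CC$. Varieties are irreducible, resolutions are projective, and
Weil divisors have integer coefficients. We put
$V=H^0\big(\PP^N,\shO_{\PP^N}(1)\big)$, and we write $H$ for the hyperplane
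class and for its pullback by any morphism to $\PP^N$.

\subsection{Fujita invariants and rational curves}
The number $a(Z)$ does not depend on the resolution, since for a birational
morphism $q\colon Y'\to Y$ of smooth varieties the divisor $K_{Y'}-q^*K_Y$ is
effective and exceptional. The two lemmas in this section are well known, and
we include the short proofs.

\begin{lemma}\label{lem:jacobian}
Let $F$ be a normal projective variety of dimension $m\ge 1$, and let
$\varphi\colon F\dashrightarrow\PP^N$ be a rational map that is generically
finite onto its image. Let $L$ be a member of the linear system without fixed
components that defines $\varphi$. Then
$$h^0\big(F,\shO_F(K_F+(m+1)L)\big)\ge 1,$$
and if equality holds, then the closure of the image of $\varphi$ is a linear
space. In particular, we always have $a(Z)\le\dim Z+1$.
\end{lemma}

\begin{proof}
Let $U\subseteq F$ be the open set on which $F$ is smooth and $\varphi$ is
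defined. Its complement has codimension at least $2$. The natural map from
$V\otimes\shO_U$ to the bundle of first-order jets of $\shO_U(L)$ is generically
surjective, and this bundle has rank $m+1$ and determinant
$\shO_U(K_F+(m+1)L)$. We obtain a nonzero map
$$\textstyle\bigwedge^{m+1}V\longrightarrow H^0\big(F,\shO_F(K_F+(m+1)L)\big),$$
whose values are the Pl\"ucker coordinates of the embedded tangent spaces to the
image of $\varphi$. If the target has dimension $1$, then these tangent spaces
all coincide, and the image is dense in a linear space.
\end{proof}

We say that a family of curves or of linear spaces \emph{sweeps out} $Z$ if $Z$
is the closure of the union of its members. Recall that a morphism
$u\colon\PP^1\to Y$ to a smooth variety is \emph{free} if $u^*T_Y$ is globally
generated. The general member of an irreducible family of rational curves
sweeping out $Y$ is free; see \cite[\S II.3]{Kollar}. The following observation
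is used in the same way in \cite{LT}.

\begin{lemma}\label{lem:curves}
Let $M\subseteq\Mor_e(\PP^1,\PP^N)$ be an irreducible locally closed subset
whose members sweep out $Z$, and let $Y\to Z$ be a resolution. A general member
of $M$ lifts to a free curve $C$ on $Y$, and
$$\dim M\le -K_Y\cdot C+\dim Z\le e\cdot a(Z)+\dim Z.$$
In particular, an irreducible family of lines sweeping out $Z$ has dimension at
most $a(Z)+\dim Z-3$.
\end{lemma}

\begin{proof}
After shrinking $M$, we may assume that it is smooth and that the rational map
$\PP^1\times M\dashrightarrow Y$ is a morphism. This morphism is dominant, and
it induces an injection of $M$ into $\Mor(\PP^1,Y)$. A general member $C$ is
free, so $\Mor(\PP^1,Y)$ has dimension $-K_Y\cdot C+\dim Y$ at the corresponding
point. This gives the first inequality. A free curve has nonnegative degree on
every pseudoeffective class, hence $(K_Y+a(Z)H)\cdot C\ge 0$, which gives the
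second. For the last assertion, note that each line has a $3$-dimensional space
of parametrizations.
\end{proof}

\subsection{Results from birational geometry}
We use the terminology of \cite{KM} and \cite{BCHM}. Three results are needed.
The first is the existence of good minimal models for big boundaries.

\begin{theorem}[{\cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}}]\label{thm:BCHM}
Let $(Y,\Delta)$ be a projective klt pair and let $Y\to T$ be a morphism to a
normal projective variety. Suppose that $\Delta$ is big over $T$ and that
$K_Y+\Delta$ is pseudoeffective over $T$. Then $(Y,\Delta)$ has a log terminal
model $(Y_1,\Delta_1)$ over $T$, and $K_{Y_1}+\Delta_1$ is semiample over $T$.
\end{theorem}

Here $Y\dashrightarrow Y_1$ is a birational map whose inverse contracts no
divisor, $Y_1$ is projective and $\QQ$-factorial, $\Delta_1$ is the pushforward
of $\Delta$, and $(Y_1,\Delta_1)$ is klt. On a common resolution, the pullback
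of $K_Y+\Delta$ is the sum of the pullback of $K_{Y_1}+\Delta_1$ and of an
effective divisor that is exceptional over $Y_1$.

The second result limits the number of divisors through a point of a log
canonical pair.

\begin{theorem}[{\cite[Theorem 18.22]{FA}}]\label{thm:FA}
Let $(Y,\sum b_iB_i)$ be a log canonical pair, where $b_i\in\QQ_{\ge 0}$, and
where $K_Y$ and the prime divisors $B_i$ are $\QQ$-Cartier. If all the $B_i$
contain an irreducible subvariety $S$, then $\sum b_i\le\codim(S,Y)$.
\end{theorem}

The reference treats the case when $S$ is a point. The general case follows by
intersecting with $\dim S$ general very ample divisors.

The third result is a form of Kawamata--Viehweg vanishing.

\begin{theorem}\label{thm:KV}
Let $F$ be a projective klt variety and let $D$ be a $\QQ$-Cartier Weil divisor
on $F$. Then the sheaf $\shO_F(-D)$ is Cohen--Macaulay. If $D$ is nef and big,
then
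$$H^j\big(F,\shO_F(-D)\big)=0\quad\text{for}\quad j<\dim F.$$
\end{theorem}

The first assertion is \cite[Corollary 5.25]{KM}. By duality for
Cohen--Macaulay sheaves \cite[Theorem 5.71]{KM}, the second is equivalent to the
vanishing of the higher cohomology of $\shO_F(K_F+D)$, for which see
\cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}.

\section{A vanishing theorem}

\subsection{Differential forms on a complete intersection}
Let $X\subset\PP^N$ be a smooth complete intersection of degrees
$d_1,\ldots,d_c$. The conormal sequence and the Euler sequence give inclusions
of subbundles
$$\mathscr{E}:=\bigoplus_{i=1}^c\shO_X(1-d_i)\ \subseteq\
\Omega^1_{\PP^N}(1)\vert_X\ \subseteq\ V\otimes\shO_X.$$
The quotient $\shJ=(V\otimes\shO_X)/\mathscr{E}$ is a vector bundle, and it
contains $\Omega_X^1(1)$ as a subbundle. For every $k\ge 0$ we therefore have a
subbundle
\begin{equation}\label{eq:inclusion}
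\Omega_X^k(k)\ \subseteq\ \textstyle\bigwedge^k\shJ.
\end{equation}
The presentation of $\shJ$ also gives the exact Koszul complex
\begin{equation}\label{eq:Koszul}
0\longrightarrow \mathscr{C}_k\longrightarrow\cdots\longrightarrow
\mathscr{C}_1\longrightarrow \mathscr{C}_0\longrightarrow
\textstyle\bigwedge^k\shJ\longrightarrow 0,
\end{equation}
where $\mathscr{C}_j=\Sym^j\mathscr{E}\otimes\bigwedge^{k-j}V$. Note that each
$\mathscr{C}_j$ is a direct sum of line bundles $\shO_X(-\ell)$ with
$\ell\ge 0$.

\subsection{Vanishing for rational maps}
The next statement allows the map to $X$ to be undefined along a subset of large
codimension.

\begin{proposition}\label{prop:vanishing}
Let $X$ be a smooth complete intersection and let $k\ge 0$. Let $F$ be a
projective klt variety of dimension $\ge k+1$, and let $U\subseteq F$ be an open
subset whose complement $B$ is empty or has codimension $\ge k+2$. Suppose that
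$\varphi\colon U\to X$ is a morphism with $\varphi^*\shO_X(1)\simeq\shO_U(L)$,
where $L$ is a nef $\QQ$-Cartier Weil divisor on $F$. Then for every nef and big
$\QQ$-Cartier Weil divisor $D$ on $F$ we have
$$H^0\Big(U,\ \varphi^*\big(\Omega^k_X(k)\big)\otimes\shO_U(-D)\Big)=0.$$
\end{proposition}

\begin{proof}
For $\ell\ge 0$, the divisor $D+\ell L$ is nef and big. By Theorem~\ref{thm:KV},
the sheaf $\mathscr{G}_\ell=\shO_F(-D-\ell L)$ is Cohen--Macaulay, and
$H^j(F,\mathscr{G}_\ell)=0$ for $j\le k$. Its depth along $B$ is at least $k+2$,
so $H^{j+1}_B(F,\mathscr{G}_\ell)=0$ for $j\le k$. The exact sequence
$$H^j(F,\mathscr{G}_\ell)\longrightarrow H^j(U,\mathscr{G}_\ell)\longrightarrow
H^{j+1}_B(F,\mathscr{G}_\ell)$$
shows that $H^j(U,\mathscr{G}_\ell)=0$ for $j\le k$. Since $L$ is Cartier on
$U$, we have
$\mathscr{G}_\ell\vert_U\simeq\varphi^*\shO_X(-\ell)\otimes\shO_U(-D)$. It
follows that
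\begin{equation}\label{eq:terms}
H^j\big(U,\varphi^*\mathscr{C}_j\otimes\shO_U(-D)\big)=0
\quad\text{for}\quad 0\le j\le k.
\end{equation}

The complex \eqref{eq:Koszul} and the inclusion \eqref{eq:inclusion} are locally
split. They therefore remain exact after we pull back by $\varphi$ and tensor
with $\shO_U(-D)$. We break the resulting complex into short exact sequences and
use \eqref{eq:terms}, to obtain
$$H^0\big(U,\varphi^*\textstyle\bigwedge^k\shJ\otimes\shO_U(-D)\big)=0.$$
The assertion now follows from \eqref{eq:inclusion}.
\end{proof}

\section{Bounds for Fujita invariants}

\subsection{A birational model with small base locus}\label{sec:model}
In this section $Z\subseteq\PP^N$ is any variety of positive dimension with
$a=a(Z)>0$.

Let $Z'$ be a normal projective variety and let
$\varphi\colon Z'\dashrightarrow Z$ be a birational map. Then $\varphi$ is
defined by a linear system $\cH'$ of Weil divisors, without fixed components. We
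write $H'$ for a member of $\cH'$, and $B$ for the intersection of the supports
of all the members. On $Z'\smallsetminus B$, the sheaf $\shO_{Z'}(H')$ is
locally generated by one of the sections that define $\cH'$. On this open set,
therefore, $\varphi$ is a morphism and $\varphi^*\shO(1)\simeq\shO_{Z'}(H')$.

\begin{proposition}\label{prop:model}
There is a $\QQ$-factorial klt model $Z'$ as above, together with a surjective
morphism with connected fibers $g\colon Z'\to T$ to a normal projective variety
with $\dim T<\dim Z$, such that:
\begin{enumerate}
\item $K_{Z'}+aH'\sim_{\RR}g^*A$ for an ample $\RR$-divisor $A$ on $T$.
\item $H'$ is nef over $T$.
\item Every component of $B$ has codimension $>a$ in $Z'$.
\item There is a resolution $p\colon W\to Z'$ such that $\varphi\circ p$ is a
morphism and
$$K_W+aH\sim_{\RR}p^*g^*A+E,$$
with $E$ effective and $p$-exceptional.
\end{enumerate}
\end{proposition}

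\begin{proof}
Let $Y\to Z$ be a resolution. We fix an integer $\nu>a$, take the pullbacks
$H_1,\ldots,H_\nu$ to $Y$ of general hyperplanes, and put
$$\Delta=\frac{a}{\nu}\,(H_1+\cdots+H_\nu).$$
By Bertini's theorem $(Y,\Delta)$ is klt. The divisor $\Delta$ is big. By the
definition of $a$, the divisor $K_Y+\Delta$ is pseudoeffective, and it is not
big, since $a>0$ and bigness is an open condition.

Let $(Y_1,\Delta_1)$ be a log terminal model of $(Y,\Delta)$, given by
Theorem~\ref{thm:BCHM}. The semiample divisor $K_{Y_1}+\Delta_1$ defines a
morphism with connected fibers $g_1\colon Y_1\to T$, with
$K_{Y_1}+\Delta_1\sim_{\RR}g_1^*A$ and $A$ ample. This divisor is not big, so
$\dim T<\dim Z$.

Choose $\epsilon>0$ such that $(Y_1,(1+\epsilon)\Delta_1)$ is klt and
$(1+\epsilon)a$ is rational. Over $T$, the divisor
$K_{Y_1}+(1+\epsilon)\Delta_1$ is $\RR$-linearly equivalent to the big divisor
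$\epsilon\Delta_1$. Hence this pair has a log terminal model
$(Z',(1+\epsilon)\Delta')$ over $T$. We denote by $g\colon Z'\to T$ the
structure morphism. The variety $Z'$ is $\QQ$-factorial, hence also klt.

The inverse of $Y\dashrightarrow Z'$ contracts no divisor. Therefore $\cH'$ is
the pushforward of the base point free system of hyperplane sections on $Y$, and
$$\Delta'=\frac{a}{\nu}\,(H_1'+\cdots+H_\nu'),\qquad H_i'\in\cH'.$$
Pushing forward from $Y_1$ gives $K_{Z'}+\Delta'\sim_{\RR}g^*A$, which is (1).
Since $K_{Z'}+(1+\epsilon)\Delta'$ is nef over $T$, so is $\Delta'$, which is
(2).

If $S$ is a component of $B$, then each $H_i'$ has a component containing $S$.
The pair $(Z',(1+\epsilon)\Delta')$ is klt and $Z'$ is $\QQ$-factorial, so
Theorem~\ref{thm:FA} gives
$$\codim(S,Z')\ge(1+\epsilon)a>a.$$
This proves (3).

For (4), let $W$ be a common resolution of $Y$, $Y_1$ and $Z'$. The difference
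between $K_W+aH$ and the pullback of $K_{Y_1}+\Delta_1$ is $\RR$-linearly
equivalent to a sum of two effective divisors, one exceptional over $Y$ and the
other exceptional over $Y_1$. Both are exceptional over $Z'$. Finally, the
pullback of $K_{Y_1}+\Delta_1$ is $\RR$-linearly equivalent to $p^*g^*A$.
\end{proof}

We record the properties of a general fiber $F$ of $g$. It is a projective klt
variety of positive dimension. If $S\subset Z'$ is any fixed closed subset, then
$S\cap F$ is empty or has codimension at least $\codim(S,Z')$ in $F$. This
applies to $B$ and to the singular locus of $Z'$. In particular, $H'$ restricts
to a $\QQ$-Cartier Weil divisor $H_F$ on $F$, the restriction of $\cH'$ has no
fixed components, and $K_{Z'}$ restricts to $K_F$. The map $\varphi\vert_F$ is
birational onto its image. Together with (1) and (2), this gives
\begin{equation}\label{eq:fiber}
H_F\ \text{is nef and big},\qquad K_F+aH_F\equiv 0.
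\end{equation}

\begin{lemma}\label{lem:fiber}
We have $a\le\dim F+1$. If equality holds, then $\varphi$ maps $F$ birationally
onto a linear space.
\end{lemma}

\begin{proof}
Let $m=\dim F$. By Lemma~\ref{lem:jacobian}, the divisor
$K_F+(m+1)H_F\equiv(m+1-a)H_F$ has a nonzero section, so $a\le m+1$. If
$a=m+1$, this divisor is numerically trivial. Its space of sections then has
dimension $1$, and the same lemma shows that the image is linear.
\end{proof}

\subsection{Smooth complete intersections}
We prove the following more precise form of the main result.

\begin{theorem}\label{thm:precise}
Let $X$ be a smooth complete intersection of index $r$, and let $Z\subseteq X$
be a subvariety of positive dimension and of codimension $k$. Suppose that
$$a(Z)>r-k\quad\text{and}\quad a(Z)\ge k+1.$$
Then $a(Z)=k+1$, and in Proposition~\ref{prop:model} the map $\varphi$ takes a
general fiber of $g$ birationally onto a linear space of dimension $k$.
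\end{theorem}

\begin{proof}
We keep the notation of \S\ref{sec:model}, and put $n=\dim X$. It is enough to
show that $\dim F\le k$. Indeed, Lemma~\ref{lem:fiber} then gives
$$k+1\le a\le\dim F+1\le k+1,$$
and both assertions follow.

Let $Z^\circ$ be the smooth locus of $Z'\smallsetminus B$. The morphism
$\varphi\colon Z^\circ\to X$ is generically an immersion, and
$\dim Z^\circ=n-k$. Pulling back forms thus gives a nonzero map
$\varphi^*\Omega_X^{n-k}\to\omega_{Z^\circ}$. Since
$$(\Omega_X^{n-k})^\vee\simeq\Omega_X^k\otimes\omega_X^{-1}\simeq
\Omega^k_X(r),$$
we may view this map as a nonzero section
$$\sigma\in H^0\Big(Z^\circ,\ \varphi^*\big(\Omega_X^k(k)\big)\otimes
\shO_{Z^\circ}\big(K_{Z'}+(r-k)H'\big)\Big).$$

Let $F$ be a general fiber of $g$, let $U=F\smallsetminus B$, and let
$$D=-K_F-(r-k)H_F.$$
The restriction of $\sigma$ to $F\cap Z^\circ$ is nonzero. The complement of
$F\cap Z^\circ$ in $U$ has codimension at least $2$, and the sheaf
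$\varphi^*\big(\Omega_X^k(k)\big)\otimes\shO_U(-D)$ is reflexive. Therefore the
restriction extends to $U$, and
\begin{equation}\label{eq:nonzero}
H^0\Big(U,\ \varphi^*\big(\Omega^k_X(k)\big)\otimes\shO_U(-D)\Big)\ne 0.
\end{equation}

By \eqref{eq:fiber}, we have $D\equiv(a-r+k)H_F$. This is nef and big because
$a>r-k$. By Proposition~\ref{prop:model}(3), the set $B\cap F$ is empty or has
codimension $>a\ge k+1$ in $F$, hence codimension $\ge k+2$. If we had
$\dim F\ge k+1$, then Proposition~\ref{prop:vanishing}, with $L=H_F$, would
contradict \eqref{eq:nonzero}. Thus $\dim F\le k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $a(Z)>\max\{r-k,k+1\}$, then Theorem~\ref{thm:precise} gives $a(Z)=k+1$, a
contradiction. If $a(Z)=k+1>r-k$, the same theorem shows that a general point of
$Z$, and hence every point, lies on a $k$-plane contained in $Z$.
\end{proof}

\begin{remark}
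If $X$ is Fano, then $a(X)=r$. Theorem~\ref{thm:main} shows that a proper
subvariety with $a(Z)\ge a(X)$ has codimension at least $r-1$, and that if the
codimension is $r-1$, then it is covered by linear spaces of dimension $r-1$.
\end{remark}

\subsection{Singular complete intersections}
We reduce to the smooth case by taking hyperplane sections.

\begin{lemma}\label{lem:slice}
Let $Z\subseteq\PP^N$ be a variety with $a(Z)>2$. Then $\dim Z\ge 2$, and a
general hyperplane section $Z_1$ of $Z$ satisfies $a(Z_1)\ge a(Z)-1$.
\end{lemma}

\begin{proof}
We use Proposition~\ref{prop:model}, with $a=a(Z)$. By Lemma~\ref{lem:fiber}, we
have $\dim T\le\dim Z-2$. In particular $\dim Z\ge 2$, and $Z_1$ is irreducible.
The inverse image $W_1\subset W$ of the hyperplane is a resolution of $Z_1$, and
$p$ maps it birationally onto a general member $H'$ of $\cH'$. By adjunction,
\begin{equation}\label{eq:slice}
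K_{W_1}+(a-1)H\sim_{\RR}(p^*g^*A+E)\vert_{W_1}.
\end{equation}

Let $E_i$ be a component of $E$. If $p(E_i)$ has codimension $2$ in $Z'$, then
it is not contained in $B$, whose components have codimension $>2$. Hence it is
not contained in $H'$. It follows that $p(\operatorname{Supp}E)\cap H'$ has
codimension at least $2$ in $H'$.

The fibers of $g\vert_{H'}$ have positive dimension. A general complete
intersection curve in a general such fiber misses $p(\operatorname{Supp}E)$. The
strict transforms of these curves sweep out $W_1$, and the divisor in
\eqref{eq:slice} has degree $0$ on them. This divisor is therefore not big.
Since $H$ is big on $W_1$, the divisor $K_{W_1}+tH$ is not pseudoeffective for
any $t<a-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]
We argue by induction on $s$. For $s=-1$ the variety $X$ is smooth, and we apply
Theorem~\ref{thm:precise}. Let $s\ge 0$, and suppose that
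$a(Z)>\max\{r-k,k+s+2\}$, so that $a(Z)>2$. A general hyperplane section $X_1$
of $X$ is a complete intersection of index $r-1$, whose singular locus has
dimension at most $s-1$. The corresponding section $Z_1$ of $Z$ has codimension
$k$ in $X_1$. Lemma~\ref{lem:slice} gives
$$a(Z_1)>\max\{r-1-k,\ k+s+1\},$$
which contradicts the induction hypothesis.

If a component of $F_1(X)$ sweeps out a subvariety $Z$ of codimension $k$, then
by Lemma~\ref{lem:curves} its dimension is at most
$$a(Z)+n-k-3\le\max\{n+r-3-2k,\ n+s-1\}.$$
This gives the assertion about lines.
\end{proof}

\subsection{Examples}
We now check that the bounds are attained.

\begin{example}[{\bf Fermat hypersurfaces}]\label{ex:Fermat}
Let $X\subset\PP^{n+1}$ be defined by $\sum_{i=0}^{n+1}x_i^d=0$, with $d\ge 2$,
and fix $\zeta$ with $\zeta^d=-1$. For $1\le k\le n/2$, the equations
$$x_1=\zeta x_0,\quad x_3=\zeta x_2,\quad\ldots,\quad
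x_{2k-1}=\zeta x_{2k-2}$$
cut out on $X$ a cone, with vertex $\PP^{k-1}$, over the Fermat hypersurface of
dimension $n-2k$. Let $Z_k$ be an irreducible component of this cone. It has
codimension $k$ in $X$, and it is swept out by an $(n-2k)$-dimensional family of
$k$-planes, any two of which meet only along the vertex.

The morphisms of degree $e$ from $\PP^1$ to these planes form a family of
dimension
\begin{equation}\label{eq:Fermat}
(n-2k)+e(k+1)+k=e(k+1)+n-k.
\end{equation}
Lemma~\ref{lem:curves} gives $a(Z_k)\ge k+1$. On the other hand, a general
linear section of $X$ of codimension $k$ has Fujita invariant
$\max\{r-k,0\}$. Thus Theorem~\ref{thm:main} is sharp for every $k\le n/2$. For
$n/2<k<n$, the hypersurface $X$ contains linear spaces $Z$ of codimension $k$,
and these satisfy $a(Z)=\dim Z+1$.
\end{example}

\begin{example}[{\bf Cones}]
Let $X$ be the cone, with vertex $\PP^s$, over a Fermat hypersurface $X_0$ of
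dimension $n-s-1\ge 2$. By \eqref{eq:Fermat}, there is a family of lines on
$X_0$ of dimension $n-s-3$. Over each of them lies a family of lines on $X$ of
dimension $2(s+1)$. Hence $\dim F_1(X)\ge n+s-1$, and the bound for lines in
Theorem~\ref{thm:singular} is sharp.
\end{example}

\section{Applications to rational curves and linear spaces}

From now on $X$ is a smooth complete intersection as in the Introduction, of
dimension $n$ and index $r$, and $h=\lfloor n/2\rfloor$.

\subsection{Lines}
Let $\Sigma\subseteq F_1(X)$ be an irreducible closed subset, sweeping out a
subvariety $Z$ of codimension $k$. Lemma~\ref{lem:curves} and
Theorem~\ref{thm:main} give
\begin{equation}\label{eq:lines}
\dim\Sigma\le a(Z)+n-k-3\le\max\{n+r-3-2k,\ n-2\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
The scheme $F_1(X)$ is the zero locus of a section of a vector bundle of rank
$\sum(d_i+1)$ on a Grassmannian of dimension $2N-2$. All its components thus
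have dimension at least $n+r-3$. By \cite[Th\'eor\`eme 2.1]{DM}, it is nonempty
if $\min\{n+r-3,n-2\}\ge 0$, and connected if this minimum is positive.

If $r\ge 1$, then $n-2\le n+r-3$, and \eqref{eq:lines} shows that every
component has dimension $n+r-3$. This proves (1). In particular, $F_1(X)$ is
Cohen--Macaulay.

The scheme $F_1(X)$ is smooth at every free line. An irreducible component of
the closed set of non-free lines cannot sweep out $X$, so we may apply
\eqref{eq:lines} to it with $k\ge 1$. For $r\ge 1$, its codimension in $F_1(X)$
is therefore at least $\min\{2,r-1\}$. By Serre's criteria, $F_1(X)$ is reduced
for $r\ge 2$ and normal for $r\ge 3$. In the latter case $n\ge r\ge 3$, so
$F_1(X)$ is also connected, and hence irreducible. This proves (2).

Suppose now that $r\le 1$. The bound in (3) follows from \eqref{eq:lines}. Let
$\Sigma$ be a component of dimension $n-2$. A free rational curve has
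anticanonical degree at least $2$, so $\Sigma$ does not sweep out $X$, and
$k\ge 1$. By \eqref{eq:lines} we have $a(Z)\ge k+1>r-k$. Hence
Theorem~\ref{thm:precise} applies: $a(Z)=k+1$, and the general fibers of
$g\colon Z'\to T$ give a family of $k$-planes of dimension $\dim T=n-2k$.

Let $C$ be the lift of a general member of $\Sigma$ to the resolution $W$ in
Proposition~\ref{prop:model}(4). Both inequalities in Lemma~\ref{lem:curves} are
equalities, so
$$0=(K_W+a(Z)H)\cdot C=p^*g^*A\cdot C+E\cdot C.$$
Both terms on the right are nonnegative, and $A$ is ample. Thus $C$ lies in a
fiber of $g\circ p$, and this is a general fiber because $C$ passes through a
general point. A general member of $\Sigma$ therefore lies in one of our
$k$-planes. The lines in these planes form an irreducible family of dimension at
most $(n-2k)+2(k-1)=n-2$, so the closure of this family is $\Sigma$.
\end{proof}

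\begin{example}\label{ex:lines}
Let $X$ be the Fermat hypersurface of degree $d\ge 4$. The rulings of the cone
$Z_1$ in Example~\ref{ex:Fermat} form a family of dimension $n-2$. This exceeds
the expected dimension when $r\le 0$.

The normal bundle of a ruling $\ell$ in $X$ is a subbundle of
$\shO_\ell(1)^{\oplus n}$, of rank $n-1$ and degree $r-2$. Since $\ell$ moves in
an $(n-2)$-dimensional family through the vertex, this bundle is
$\shO_\ell(1)^{\oplus(n-2)}\oplus\shO_\ell(2-d)$. The tangent space to $F_1(X)$
at $\ell$ thus has dimension $2n-4$, which is larger than $n+r-3=2n-d-1$. It
follows that $F_1(X)$ is not reduced when $r=1$, and not normal when $r=2$.
\end{example}

\begin{remark}
The assumption on the characteristic cannot be dropped. In characteristic
$p\ge 3$, the lines on the Fermat hypersurface of degree $p+1$ form a family of
dimension $2n-4$, larger than the expected one; see \cite{Collino} for quartic
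threefolds in characteristic $3$.
\end{remark}

\subsection{Rational curves of arbitrary degree}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:jacobian}, every subvariety
$Z\subseteq X$ of positive dimension and of codimension $k$ satisfies
\begin{equation}\label{eq:cases}
a(Z)\le r-k\qquad\text{or}\qquad a(Z)\le\min\{k,n-k\}+1.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Let $M$ be a component of $\Mor_e(\PP^1,X)$, sweeping out a subvariety $Z$ of
codimension $k$. By Lemma~\ref{lem:curves}, we have
$\dim M\le e\cdot a(Z)+n-k$. In the first case of \eqref{eq:cases}, this is at
most $re+n$. In the second case, if $k\le h$, then
$$\dim M\le e(k+1)+n-k\le e(h+1)+n-h,$$
since $e\ge 1$. If $k>h$, then $n-k\le h$, and
$$\dim M\le e(n-k+1)+n-k\le e(h+1)+n-h.$$

On a Fermat hypersurface, \eqref{eq:Fermat} with $k=h$ gives a family of
dimension $e(h+1)+n-h$. Moreover, every component of $\Mor_e(\PP^1,X)$ has
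dimension at least $re+n$ by \cite[Theorem II.1.2]{Kollar}. Equality follows.
\end{proof}

\subsection{Linear subspaces}
We reduce the study of $m$-planes to that of the lines through a general point.

\begin{lemma}\label{lem:planes}
If an irreducible family $\Sigma$ of $m$-planes in $\PP^N$, with $m\ge 1$,
sweeps out $Z$, then
$$\dim\Sigma\le\dim Z-m+m\big(a(Z)-m-1\big).$$
\end{lemma}

\begin{proof}
Let $z\in Z$ be a general point, and let $C_z\subseteq\PP^{N-1}$ be the closed
set parametrizing the lines in $Z$ through $z$. Each such line belongs to a
component of $F_1(Z)$ that sweeps out $Z$. By Lemma~\ref{lem:curves}, it follows
that $y:=\dim C_z\le a(Z)-2$.

The members of $\Sigma$ through $z$ form a family of dimension
$\dim\Sigma+m-\dim Z$, and they give distinct $(m-1)$-planes in $C_z$. A general
linear projection $C_z\to\PP^y$ is finite. It therefore induces a map with
finite fibers from the set of $(m-1)$-planes in $C_z$ to the Grassmannian of
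$(m-1)$-planes in $\PP^y$. Hence
$$\dim\Sigma+m-\dim Z\le m(y-m+1)\le m\big(a(Z)-m-1\big),$$
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
Let $\Sigma$ be a component of $F_m(X)$, sweeping out a subvariety $Z$ of
codimension $k$. We combine Lemma~\ref{lem:planes} with \eqref{eq:cases}. If
$a(Z)\le r-k$, then
$$\dim\Sigma\le n+m(r-m-2)-k(m+1).$$
Otherwise, for $k\le h$ we obtain
$$\dim\Sigma\le n-m(m+1)+(m-1)k\le(m+1)(h-m)+n-2h,$$
and for $k>h$ we obtain
$$\dim\Sigma\le(m+1)(n-k-m)\le(m+1)(h-m).$$
This proves the inequality in the theorem.

The second term of the maximum exceeds the first by $(m-1)h-m(r-1)$. On a Fermat
hypersurface, the $m$-planes contained in the $h$-planes that sweep out $Z_h$ in
Example~\ref{ex:Fermat} form a family of dimension $(m+1)(h-m)+n-2h$. This gives
the last assertion.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Beh06]{Beh1}
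R.~Beheshti, \emph{Lines on projective hypersurfaces},
J. Reine Angew. Math. \textbf{592} (2006), 1--21.

\bibitem[Beh14]{Beh2}
R.~Beheshti, \emph{Hypersurfaces with too many rational curves},
Math. Ann. \textbf{360} (2014), 753--768.

\bibitem[BR21]{BR}
R.~Beheshti and E.~Riedl, \emph{Linear subspaces of hypersurfaces},
Duke Math. J. \textbf{170} (2021), 2263--2288.

\bibitem[BCHM10]{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[BHB06]{BHB}
T.~Browning and D.~R.~Heath-Brown,
\emph{The density of rational points on non-singular hypersurfaces, II},
with an appendix by J.~Starr,
Proc. London Math. Soc. \textbf{93} (2006), 273--303.

\bibitem[BS23]{BS}
T.~Browning and W.~Sawin,
\emph{Free rational curves on low degree hypersurfaces and the circle method},
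Algebra Number Theory \textbf{17} (2023), 719--748.

\bibitem[BV17]{BV}
T.~Browning and P.~Vishe,
\emph{Rational curves on smooth hypersurfaces of low degree},
Algebra Number Theory \textbf{11} (2017), 1657--1675.

\bibitem[Can21]{Canning}
S.~Canning,
\emph{On a conjecture on the variety of lines on a Fano complete intersection},
Comm. Algebra \textbf{49} (2021).

\bibitem[Col79]{Collino}
A.~Collino, \emph{Lines on quartic threefolds},
J. London Math. Soc. \textbf{19} (1979), 257--267.

\bibitem[CS09]{CS}
I.~Coskun and J.~Starr, \emph{Rational curves on smooth cubic hypersurfaces},
Int. Math. Res. Not. (2009), 4626--4641.

\bibitem[DM98]{DM}
O.~Debarre and L.~Manivel,
\emph{Sur la vari\'et\'e des espaces lin\'eaires contenus dans une intersection
compl\`ete}, Math. Ann. \textbf{312} (1998), 549--574.

\bibitem[Ein88]{Ein}
L.~Ein, \emph{Subvarieties of generic complete intersections},
Invent. Math. \textbf{94} (1988), 163--169.

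\bibitem[HJ17]{HJ}
C.~Hacon and C.~Jiang,
\emph{On Fujita invariants of subvarieties of a uniruled variety},
Algebr. Geom. \textbf{4} (2017), 304--310.

\bibitem[HMP98]{HMP}
J.~Harris, B.~Mazur, and R.~Pandharipande, \emph{Hypersurfaces of low degree},
Duke Math. J. \textbf{95} (1998), 125--160.

\bibitem[JLR26]{JLR}
E.~Jovinelly, B.~Lehmann, and E.~Riedl,
\emph{Finding large families of rational curves through Bend-and-Break},
preprint, arXiv:2608.27696 (2026).

\bibitem[KMM87]{KMM}
Y.~Kawamata, K.~Matsuda, and K.~Matsuki,
\emph{Introduction to the minimal model problem},
Algebraic geometry, Sendai 1985, Adv. Stud. Pure Math. \textbf{10} (1987),
283--360.

\bibitem[K$^+$92]{FA}
J.~Koll\'ar et al., \emph{Flips and abundance for algebraic threefolds},
Ast\'erisque \textbf{211} (1992).

\bibitem[Kol96]{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[KM98]{KM}
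J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties},
Cambridge University Press, 1998.

\bibitem[LaT10]{LaT}
J.~M.~Landsberg and O.~Tommasi,
\emph{On the Debarre--de Jong and Beheshti--Starr conjectures on hypersurfaces
with too many lines}, Michigan Math. J. \textbf{59} (2010), 573--588.

\bibitem[LT19]{LT}
B.~Lehmann and S.~Tanimoto,
\emph{Geometric Manin's conjecture and rational curves},
Compos. Math. \textbf{155} (2019), 833--862.

\bibitem[LTT18]{LTT}
B.~Lehmann, S.~Tanimoto, and Y.~Tschinkel,
\emph{Balanced line bundles on Fano varieties},
J. Reine Angew. Math. \textbf{743} (2018), 91--131.

\bibitem[RY19]{RY}
E.~Riedl and D.~Yang,
\emph{Kontsevich spaces of rational curves on Fano hypersurfaces},
J. Reine Angew. Math. \textbf{748} (2019), 207--225.

\bibitem[Voi96]{Voisin}
C.~Voisin,
\emph{On a conjecture of Clemens on rational curves on hypersurfaces},
J. Differential Geom. \textbf{44} (1996), 200--213.

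\end{thebibliography}

\end{document}
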